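# Distinguished ℓ-modular representations of p-adic groups: congruences, and a classification for ℓ = 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H$ be a unimodular spherical subgroup of a reductive $p$-adic group $G$, and let $\ell\ne p$ be a prime. We prove that an irreducible $\overline{\mathbb F}_\ell$-representation is a subquotient of $C^\infty(H\backslash G)$ if and only if it occurs in the reduction of a distinguished irreducible $\overline{\mathbb Q}_\ell$-representation. Multiplicities cannot drop under reduction. Outside a finite set of primes depending on the depth, every irreducible representation has a lift with the same multiplicity. For the Galois involution of $\mathrm{GL}_n$ and $\ell=2$, we classify all distinguished irreducible representations: they are exactly the conjugate-selfdual ones.

## 1. Introduction

**1.1.** Let $F$ be a finite extension of $\mathbb Q_p$, let $G$ be a connected reductive $F$-group and let $H$ be an algebraic $F$-subgroup. We call $H$ *$F$-spherical* if $HP$ is Zariski dense in $G$ for some minimal parabolic $F$-subgroup $P$. All spherical subgroups, and in particular all symmetric subgroups, have this property.

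For a smooth representation $\pi$ of $G(F)$ over an algebraically closed field $R$ of characteristic different from $p$, put
$$m(\pi)=\dim \mathrm{Hom}_{H(F)}(\pi,R).$$
We call $\pi$ *distinguished* if $m(\pi)\neq0$. The modular theory asks two questions. How does distinction behave under reduction mod $\ell$? Which irreducible modular representations are distinguished?

**1.2.** The most studied case is the pair $(\mathrm{GL}_n(F),\mathrm{GL}_n(F_0))$, where $F/F_0$ is quadratic with non-trivial automorphism $\sigma$. The following results are known.

1. A distinguished irreducible representation has multiplicity one and is *$\sigma$-selfdual*, that is, $\pi^\vee\simeq\pi^\sigma$ ([Sé], Theorem 4.1).
2. Distinguished integral cuspidal representations have distinguished reductions [KM], and distinguished supercuspidal $\overline{\mathbb F}_\ell$-representations have distinguished lifts ([Sé], [CLL]).
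3. For odd $p$, Kurinczuk, Matringe and Sécherre determined which cuspidal representations have a distinguished lift. They also showed, under a parity condition, that a distinguished cuspidal representation occurs in the reduction of a distinguished generic one ([KMS1], Propositions 6.1, 6.2 and Corollary 5.3).
4. For odd $p$, they then proved that a cuspidal representation is distinguished exactly when it has a distinguished lift if $\ell\ne2$, and exactly when it is $\sigma$-selfdual if $\ell=2$ [KMS2].

Results (2)–(4) concern cuspidal representations and this one pair. Here we treat all irreducible representations.

**1.3.** Our main theorem addresses the first question for every spherical pair.

**Theorem 1.1.** *Let $H$ be $F$-spherical and let $\ell\neq p$ be a prime.*

1. *Let $\widetilde\pi$ be an irreducible $\overline{\mathbb Q}_\ell$-representation with an admissible $\overline{\mathbb Z}_\ell$-lattice $\mathcal L$. Every $H(F)$-invariant linear form on $\widetilde\pi$ is bounded on $\mathcal L$, and $m(\widetilde\pi)\le m(\mathcal L\otimes\overline{\mathbb F}_\ell)<\infty$.*
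2. *Suppose that $H(F)$ is unimodular. For an irreducible $\overline{\mathbb F}_\ell$-representation $\pi$, the following are equivalent:*
   - *(a) $\pi$ is a subquotient of $C^\infty(H(F)\backslash G(F),\overline{\mathbb F}_\ell)$;*
   - *(b) $\pi$ occurs in the reduction of a distinguished integral irreducible $\overline{\mathbb Q}_\ell$-representation.*

   *In particular, (b) holds whenever $\pi$ is distinguished.*
3. *For each $d\geq 0$ there is a finite set of primes such that, for $\ell$ outside this set, every irreducible $\overline{\mathbb F}_\ell$-representation $\pi$ of depth at most $d$ has a lift $\widetilde\pi$ with $m(\widetilde\pi)=m(\pi)$. Such a $\pi$ is therefore distinguished if and only if it has a distinguished lift.*

**Corollary 1.2.** *If $H$ is $F$-spherical and $H(F)$ is unimodular, every distinguished supercuspidal $\overline{\mathbb F}_\ell$-representation occurs in the reduction of a distinguished cuspidal representation. If $G(F)$ is a general linear group over a field, it has a distinguished lift.*

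Unimodularity is needed in (2). For a Borel subgroup of $\mathrm{PGL}_2$, only the trivial representation is distinguished, although $C^\infty(\mathbb P^1(F))$ has other subquotients. Exceptional primes do occur in (3), by [KMS1], Proposition 6.2 and the next theorem.

**1.4.** For the Galois pair and $\ell=2$, we answer the second question completely. Here the local fields may have positive characteristic.

**Theorem 1.3.** *Let $F/F_0$ be a quadratic extension of non-Archimedean local fields of odd residual characteristic, and let $R$ be algebraically closed of characteristic $2$. An irreducible $R$-representation of $\mathrm{GL}_n(F)$ is $\mathrm{GL}_n(F_0)$-distinguished if and only if it is $\sigma$-selfdual.*

The invariant linear form is $v\mapsto B(v,v)^{1/2}$, where $B$ is the bilinear form expressing selfduality. Restricting a symmetric form to the diagonal is a familiar device in characteristic 2, appearing in Fong's lemma and in the Tate cohomology of [TV]. The work lies in showing that the restriction is non-zero.

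**1.5.** Theorem 1.1 rests on a bound for denominators.

**Theorem 1.4.** *If $H$ is $F$-spherical and $K$ is an open pro-$p$ subgroup of $G(F)$, then $\mathbb Z[1/p][H(F)\backslash G(F)/K]$ is finitely generated over the Hecke algebra $\mathbb Z[1/p][K\backslash G(F)/K]$.*

With complex coefficients, finiteness of multiplicities was proved by Delorme for symmetric pairs [Del] and by Sakellaridis and Venkatesh for wavefront varieties of split groups [SV]. Aizenbud, Avni and Gourevitch related it to finite generation [AAG]. Finite generation over $\mathbb C$ does not control denominators. For symmetric pairs, Theorem 1.4 may overlap with the recent algebraic theory of intertwining periods of Chen and Matringe [CM].

We follow [SV] in degenerating $H$ at infinity to a subgroup normalized by a split torus. The key point is that this torus acts on coinvariants by operators which are *integral* over the Bernstein centre with coefficients in $\mathbb Z_\ell$. This can be checked in characteristic zero. It follows from the finiteness theorem of Dat, Helm, Kurinczuk and Moss [DHKM] and a vanishing result for cuspidal periods. We prove the latter with Poincaré series, as in [PSP], in the spirit of the global vanishing theorems of [AGR]. The passage from Theorem 1.4 to Theorem 1.1(2) is a non-commutative form of the Deligne–Serre lifting lemma.

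We do not classify the distinguished irreducible representations for odd $\ell$, and the finite set in Theorem 1.1(3) is not made explicit.

**Structure of the paper.** Sections 2 and 3 contain notation and background. Section 4, which is independent of the later ones, proves Theorem 1.3. Sections 5 and 6 provide the geometric and analytic ingredients of Theorem 1.4, which is proved in Section 7. Theorem 1.1 and its corollary are proved in Section 8.

## 2. Notation

**2.1.** Except in Section 4, the field $F$ has characteristic zero. We write $\mathcal O_F$, $\mathfrak p$, $\varpi$ and $q$ for its ring of integers, its maximal ideal, a uniformizer and its residual cardinality. Algebraic groups are linear and defined over $F$.

Fix a minimal parabolic subgroup $P=L_0N$ of $G$ and a maximal split torus $A\subseteq L_0$. Let $Z_G$ be the maximal split central torus of $G$. For a connected group $H$, let $H^1$ be the identity component of the common kernel of its $F$-rational characters. Then $H/H^1$ is a split torus, and $H^1$ has no non-trivial $F$-rational character.

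Representations are smooth, and parabolic induction is unnormalized. We write $V_H$ for the $H(F)$-coinvariants of $V$.

**2.2.** For an open pro-$p$ subgroup $K$ and a $\mathbb Z[1/p]$-algebra $R$, put
$$\mathcal P_R=R[G(F)/K],\qquad \mathcal H_R=R[K\backslash G(F)/K],\qquad \mathcal M_R=(\mathcal P_R)_H .$$
The algebra $\mathcal H_R$ acts on the right of $\mathcal P_R$ as its algebra of $G(F)$-endomorphisms. The right module $\mathcal M_R$ is free over $R$ with basis $H(F)\backslash G(F)/K$. We omit the subscript when $R=\mathbb Z[1/p]$.

**2.3.** A stable lattice is *admissible* if its fixed vectors under any compact open subgroup form a finitely generated module. An irreducible $\overline{\mathbb Q}_\ell$-representation with such a lattice is *integral*. Its *reduction* is the semisimplification of the lattice modulo the maximal ideal. This has finite length and is independent of the lattice ([V3], Theorem 1). A *lift* of $\pi$ is an integral irreducible representation with reduction $\pi$.

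## 3. Basic results

**3.1.** By Borel and Serre [BS], the $F$-points of a homogeneous space form finitely many rational orbits. In particular, a surjective homomorphism of algebraic groups has image of finite index on $F$-points. We also need the following result.

**Theorem 3.1** (Knop–Zhgoon, [KZ], Corollary 1.3). *If $H$ is $F$-spherical, then $H(F)\backslash G(F)/P(F)$ is finite.*

Conversely, if finitely many $(H,P)$-double cosets of rational points cover a Zariski dense set, then $H$ and its identity component are $F$-spherical.

**Lemma 3.2.** *Let $H$ be connected and $F$-spherical, let $S\subseteq G$ be a split torus normalizing $H$, and put $H'=HS$. Let $Q$ be any parabolic $F$-subgroup, with Levi quotient $L$.*

1. *The group $H'\cap Q$ contains a split torus mapping onto $H'/H$.*
2. *The identity component $H_L$ of the image of $H\cap Q$ in $L$ is $F$-spherical in $L$.*

*Proof.* The group $S(F)$ permutes the finite set $Q(F)\backslash G(F)/H(F)$. The stabilizer of the trivial double coset is Zariski dense in $S$ and contained in $(H'\cap Q)H$. Thus $H'\cap Q$ maps onto the split torus $H'/H$. So does a maximal $F$-torus of $H'\cap Q$, and so does its split part. This proves (1).

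Let $P'\subseteq Q$ be a minimal parabolic subgroup. Two points of $P'(F)\backslash Q(F)$ in one $H(F)$-orbit lie in one $(H\cap Q)(F)$-orbit. There are therefore finitely many such orbits, which proves (2). ∎

**3.2.** We use the following results of [DHKM] (Theorems 1.1, 1.2 and Corollaries 1.5, 1.6).

**Theorem 3.3.** *Let $\ell\ne p$ and let $R$ be a noetherian $\mathbb Z_\ell$-algebra. Let $\mathfrak Z_R$ be the centre of the category of $R$-representations of $G(F)$.*

1. *The algebra $\mathcal H_R$ is finite over its centre, which is a finitely generated $R$-algebra.*
2. *If $V$ is a finitely generated $R$-representation, then $V^{K'}$ is a finitely generated $\mathfrak Z_R$-module for every compact open subgroup $K'$.*
3. *Parabolic induction preserves finite generation.*
4. *An irreducible $\overline{\mathbb Q}_\ell$-representation is integral if and only if its cuspidal support is.*

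**3.3.** Fix $d\geq 0$. The representations of depth at most $d$ form a direct factor of the category of $\mathbb Z[1/p]$-representations, and this factor has a finitely generated projective generator ([Dat], Appendix). If $K$ is small enough, all of them are therefore generated by their $K$-fixed vectors. We may also choose $K$ so that $\mathcal H$ is a finitely generated algebra, by Bernstein's argument with the Cartan decomposition ([BD], [V1] II.2).

There is then a central idempotent $\varepsilon\in\mathcal H$ such that $V\mapsto V^K$ is an equivalence from $R$-representations of depth at most $d$ to left $\varepsilon\mathcal H_R$-modules. Its inverse is $E\mapsto\mathcal P\otimes_{\mathcal H}E$. Consequently
$$V_H=\mathcal M\otimes_{\mathcal H}V^K. \tag{3.1}$$
Since $\mathcal H$ is finitely generated, finite-dimensional modules over $\overline{\mathbb F}_\ell$ or $\overline{\mathbb Q}_\ell$ are defined over finite extensions of $\mathbb F_\ell$ or $\mathbb Q_\ell$.

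**Lemma 3.4.** *Let $\mathcal O$ be the ring of integers of a finite extension of $\mathbb Q_\ell$. If an $\varepsilon\mathcal H_{\mathcal O}$-module $E$ is free of finite rank over $\mathcal O$, then $V=\mathcal P\otimes_{\mathcal H}E$ is an admissible lattice.*

*Proof.* By the equivalence, $V$ is torsion free and finitely generated, and $\mathrm{End}_{G(F)}(V)=\mathrm{End}_{\mathcal H}(E)$ is finite over $\mathcal O$. Now apply Theorem 3.3(2). ∎

## 4. The case ℓ = 2

In this section, $F/F_0$ and $R$ are as in Theorem 1.3. Distinction implies $\sigma$-selfduality by [Sé], Theorem 4.1. We prove the converse.

**4.1.** Put $G_m=\mathrm{GL}_m(F)$. Let $P_m=G_{m-1}U_m$ be the mirabolic subgroup, where $U_m\simeq F^{m-1}$ consists of column vectors. Fix a non-trivial $R$-character $\psi$ of $F$ which is trivial on $F_0$, so that $\psi\circ\sigma=\psi^{-1}$.

We identify a row vector $\xi\in F^{m-1}$ with the character $u\mapsto\psi(\xi u)$ of $U_m$, and put $\xi_0=(0,\dots,0,1)$. For a representation $V$ of $P_m$ with $m\geq2$, let $\Phi(V)$ be its space of $(U_m,\xi_0)$-coinvariants. It is a representation of $P_{m-1}$. If $\Phi(V)=0$, then $U_m$ acts trivially on $V$ ([BZ] §3, [V1] III.1).

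Start with an irreducible representation $\pi$ of $G_n$, restricted to $P_n$. Pass from $P_m$ to $P_{m-1}$ by applying $\Phi$ if the result is non-zero, and by restricting otherwise. After $n-1$ steps we obtain a vector space $E(\pi)$. This is the iterated highest derivative of $\pi$.

**Theorem 4.1** (Zelevinsky [Ze] in characteristic zero; Vignéras [V2], Chapter V; see also [MS], Section 9). *The space $E(\pi)$ has dimension one.*

This is the uniqueness of the degenerate Whittaker model. In the classification by multisegments, $\pi$ is a subquotient of a product of segment representations whose successive highest derivatives have the same orders as those of $\pi$. The Leibniz rule gives dimension one for that product.

**4.2.** A *$\sigma$-form* on a representation $V$ of $G_m$ or $P_m$ is a non-degenerate symmetric bilinear form $B$ with $B(gv,\sigma(g)w)=B(v,w)$ for all $g,v,w$. It is *alternating* if $B(v,v)=0$ for all $v$.

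**Lemma 4.2.** *A $\sigma$-form $B$ on a representation $V$ of $P_m$ induces a $\sigma$-form $B'$ on $\Phi(V)$. If $B$ is alternating, so is $B'$.*

*Proof.* Each compact open set $\Omega$ of row vectors defines a spectral projector $e_\Omega$ for the action of $U_m$ on $V$. It is additive in $\Omega$, and $g^{-1}e_\Omega g=e_{\Omega g}$ for $g\in G_{m-1}$. For $j\geq1$, put
$$\Omega_j=\xi_0+(\mathfrak p^j)^{m-1},\qquad e_j=e_{\Omega_j},\qquad K_j=1+\mathrm{Mat}_{m-1}(\mathfrak p^j).$$
The projector $e_j$ is the average against $\xi_0^{-1}$ over a $\sigma$-stable compact subgroup of $U_m$. Since $\psi\circ\sigma=\psi^{-1}$, it is self-adjoint for $B$. The kernel of $V\to\Phi(V)$ is the union of the kernels of the $e_j$.

Suppose that $v$ and $w$ are fixed by $K_j$. Then $B(e_{\Omega k}v,w)=B(e_\Omega v,w)$ for $k\in K_j$. Since $K_j$ acts transitively on $\Omega_j$, all balls of a given radius in $\Omega_j$ give the same value. Any coset of an $\mathcal O_F$-lattice is a disjoint union of small balls of equal radius, and their number is a power of $q$, hence is $1$ in $R$. Thus $B(e_\Omega v,w)$ takes the same value on all lattice cosets $\Omega\subseteq\Omega_j$. Call this value $B'(v,w)$.

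We have $B'(v,w)=B(e_jv,e_jw)$ for large $j$. So $B'$ is a symmetric bilinear form on $\Phi(V)$, and it is alternating if $B$ is. It has the required invariance because $P_{m-1}$ fixes $\xi_0$ and permutes the lattice cosets containing $\xi_0$.

Finally, let $v$ be fixed by $K_j$ and lie in the radical of $B'$. Given $w\in V$, let $w'$ be its average over $K_j$. Since $e_jv$ is fixed by $K_j$,
$$B(e_jv,w)=B(e_jv,w')=B'(v,w')=0.$$
Hence $e_jv=0$, and $v$ has zero image in $\Phi(V)$. ∎

**4.3.** Let $\pi$ be irreducible and $\sigma$-selfdual. It carries a non-degenerate bilinear form $B$ with $B(gv,\sigma(g)w)=B(v,w)$, unique up to a scalar. The transpose of $B$ is $cB$ with $c^2=1$. Thus $c=1$, and $B$ is a $\sigma$-form.

If $B$ were alternating, Lemma 4.2 would give a non-degenerate alternating form on $E(\pi)$. This is impossible by Theorem 4.1. Therefore the map
$$v\longmapsto B(v,v)^{1/2}$$
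is non-zero. It is linear because $B$ is symmetric and $R$ has characteristic 2, and it is $\mathrm{GL}_n(F_0)$-invariant. This proves Theorem 1.3. ∎

**Remark 4.3.** The proof also works with $\sigma$ replaced by conjugation by $\mathrm{diag}(1,-1,1,\dots)$ and any non-trivial $\psi$. Thus every selfdual irreducible $R$-representation of $\mathrm{GL}_n(F)$ is distinguished by $\mathrm{GL}_{\lceil n/2\rceil}(F)\times\mathrm{GL}_{\lfloor n/2\rfloor}(F)$.

## 5. Degenerations

In this section, $H$ is $F$-spherical and $X=H\backslash G$.

**5.1.** We prove two propositions. The first is a uniform version of the polar decomposition of Knop and Krötz [KK]. Its proof follows Knop's approach to the local structure theorem.

**Proposition 5.1.** *There are a finite set $\mathcal Y\subseteq X(F)$, compact open subgroups $K_1\subseteq K_0$ of $G(F)$ and a compact set $C\subseteq P(F)$ with the following property. For every $x\in X(F)$, there are $g\in K_0$ and $a\in A(F)$ such that $xgK_1\subseteq\mathcal YaC$.*

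**Proposition 5.2.** *Let $(x_n)$ be a sequence in $X(F)$ with stabilizers $H_n$, and let $\mathcal U$ be a non-principal ultrafilter on $\mathbb N$. There is a connected $F$-spherical subgroup $H_\infty$ with Lie algebra $\lim_{\mathcal U}\mathrm{Lie}(H_n)$ such that every element of $H_\infty(F)$ is a $\mathcal U$-limit of elements $h_n\in H_n(F)$.*

**5.2.** We begin the proof of Proposition 5.1. By Chevalley's theorem, $X$ is the orbit of a line in a representation of $G$. The orbit of a non-zero vector of this line under $G\times\mathbb G_m$ is quasi-affine and $F$-spherical, and its $F$-points map onto $X(F)$. We may therefore assume that $X$ is open and dense in an affine $G$-variety $\overline X$.

Let $X^\circ$ be the open $P$-orbit, which has $F$-points. An *eigenfunction* will mean a non-zero $P$-eigenvector in $F[\overline X]$.

**Lemma 5.3.** *Let $E\subseteq F[\overline X]^N$ be a non-zero finite-dimensional $P$-stable subspace on which $A$ acts by a character. For some $k\ge1$, the image of $\mathrm{Sym}^kE$ in $F[\overline X]$ contains an eigenfunction.*

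*Proof.* Evaluation at a point of $X^\circ(F)$ is a non-zero rational vector of $E^*$. The group $L_0^1$ is anisotropic. By Kempf's theorem ([Ke], Section 4), the closure of the $L_0^1$-orbit of this vector does not contain $0$. So some homogeneous $L_0^1$-invariant polynomial of positive degree, defined over $F$, does not vanish on it. Since $P=L_0^1AN$, its image is an eigenfunction. ∎

**5.3.** By the lemma, the ideal of $\overline X\setminus X^\circ$ contains an eigenfunction $f_0$. Choose further eigenfunctions $f_1,\dots,f_r$ so that the characters $\chi_0,\dots,\chi_r$ of the $f_j$ span, over $\mathbb Q$, the characters of all eigenfunctions. Put $f=\prod f_j$ and $\chi=\prod\chi_j$. Then $X^\circ=\{f\ne0\}$.

Let $Q=LU\supseteq P$, with $L\supseteq L_0$, be the stabilizer of the line $Ff$. It preserves $X^\circ$. The character $\chi$ is orthogonal to the coroots of $L$ and positive on those of $U$. The $\chi_j$ are dominant, so they too are orthogonal to the coroots of $L$.

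For $x\in X^\circ$, let $\mu(x)\in\mathfrak g^*$ be the logarithmic derivative at $1$ of $g\mapsto f(xg)$. The map $\mu$ is $Q$-equivariant and takes values in the affine space of linear forms extending $d\chi$ on $\mathrm{Lie}(Q)$. By the positivity of $\chi$, this affine space is a principal homogeneous space under $U$. It has an $L$-fixed point. If $Y$ is the fibre of $\mu$ over this point, we obtain an isomorphism
$$Y\times U\simeq X^\circ,\qquad (y,u)\mapsto yu,$$
where $u$ is determined by $\mu(yu)$. The variety $Y$ is affine, $L$-stable and homogeneous under $P\cap L$.

Let $A_0$ be the identity component of the common kernel of the $\chi_j$ in $A$. We claim that $N\cap L$ and $A_0$ act trivially on $Y$. Let $V$ be an irreducible $L$-submodule of $F[Y]$, with highest $A$-weight $\lambda$ and highest weight space $E\subseteq F[Y]^{N\cap L}=F[X^\circ]^N$. Applying Lemma 5.3 to $f^kE$ for large $k$, we see that $\lambda$ lies in the rational span of the $\chi_j|_A$. Hence $\lambda$ is trivial on $A_0$ and fixed by the relative Weyl group of $L$. It is therefore the only $A$-weight of $V$, and the claim follows.

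Thus $Y$ is homogeneous under $L_0$. Since $L_0(F)/A(F)$ is compact, we have
$$Y(F)=\mathcal Y\,A(F)\,C_0 \tag{5.1}$$
with $\mathcal Y\subseteq Y(F)$ finite and $C_0\subseteq L_0(F)$ compact.

**5.4.** Fix a compact open subgroup $K_0$. The functions $f_{j,x}:g\mapsto f_j(xg)$, for $x\in X(F)$, are non-zero and span a finite-dimensional space $W_j$. Give it the supremum norm on $K_0$.

The product of the projective spaces of the $W_j$ is compact, and $K_0$ is Zariski dense. Hence there is $c>0$ such that every $x\in X(F)$ admits a $g\in K_0$ with
$$|f_j(xg)|\geq c\,\|f_{j,x}\|\quad\text{for all }j. \tag{5.2}$$
By equicontinuity, there is an open subgroup $K_1\subseteq K_0$, independent of $x$, such that (5.2) implies $|f_j(xgk)|=|f_j(xg)|$ for all $k\in K_1$.

By (5.2), the values $\mu(xgk)$ are bounded independently of $x$ and $k$. Using (5.1), we can write $xgk=y_ka_kc_k$, with $y_k\in\mathcal Y$, $a_k\in A(F)$ and $c_k$ in a fixed compact subset of $P(F)$. The ratios $|\chi_j(a_k)|/|f_j(xg)|$ are bounded above and below. So $a_ka_1^{-1}$ lies in a fixed compact set modulo $A_0(F)$. Since $A_0$ acts trivially on $Y$, Proposition 5.1 follows with $a=a_1$. ∎

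**5.5.** We now prove Proposition 5.2. Let $F^*$ be the ultrapower of $F$ along $\mathcal U$, and let $\mathcal O^*$ be the subring of classes of bounded sequences. It is a henselian valuation ring, being a coarsening of the ultrapower of $\mathcal O_F$. It contains $F$, and its residue map is $\lim_{\mathcal U}:\mathcal O^*\to F$.

Let $\mathcal G$ be the schematic closure in $G_{\mathcal O^*}$ of the stabilizer of $(x_n)\in X(F^*)$. It is a flat group scheme of finite type over a valuation ring, hence is of finite presentation ([RG], I.3.4.7). Its fibres have characteristic zero, so it is smooth. Let $J\subseteq G$ be its special fibre. Then $\mathrm{Lie}(J)=\lim_{\mathcal U}\mathrm{Lie}(H_n)$. By Hensel's lemma, $J(F)$ is exactly the set of $\mathcal U$-limits of bounded sequences $h_n\in H_n(F)$. Let $H_\infty$ be the identity component of $J$.

It remains to prove that $J$ is $F$-spherical. Choose $g_n,a_n$ for $x_n$ by Proposition 5.1, and put $g=\lim_{\mathcal U}g_n$. For each $k\in K_1$, there is $y(k)\in\mathcal Y$ such that
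$$x_ng_nk=y(k)a_nc_n(k),\qquad c_n(k)\in C,$$
for $\mathcal U$-almost all $n$. If $y(k)=y(k')$, the bounded sequence $g_nk\,c_n(k)^{-1}c_n(k')\,k'^{-1}g_n^{-1}$ lies in $H_n(F)$. Passing to the limit gives $gk\in J(F)gk'P(F)$. So finitely many double cosets cover the Zariski dense set $gK_1$. ∎

## 6. Cuspidal periods

In this section, representations have complex coefficients. We prove the following result.

**Proposition 6.1.** *Let $H$ be connected and $F$-spherical, and let $S\subseteq G$ be a split torus normalizing $H$. If $\rho_{H^1}\neq0$ for some irreducible cuspidal representation $\rho$ of $G(F)$, then $S\subseteq Z_GH$.*

**6.1.** Replace $G$ by $G^1$, and replace $H$ and $S$ by the identity components of $Z_GH\cap G^1$ and $Z_GS\cap G^1$. This does not change $H^1$, and $\rho$ restricts to a finite sum of cuspidal representations. We may therefore assume $Z_G=1$. Suppose for a contradiction that $H'=HS$ is not equal to $H$, and put $T=H'/H^1$.

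Take an $H^1(F)$-invariant form $\Lambda$ on $\rho$ and a vector $v$ with $\Lambda(v)\ne0$. By Schur orthogonality, there is a matrix coefficient $f$ of $\rho^\vee$ with $\rho(f)v=v$. Then
$$\Lambda(v)=\int_{H^1(F)\backslash G(F)}\Lambda(\rho(g)v)\int_{H^1(F)}f(hg)\,dh\,dg .$$
After translating $f$, we get a compactly supported cusp form with
$$\int_{H^1(F)}f(h)\,dh\ne0. \tag{6.1}$$

**6.2.** We next arrange that the groups are defined over a number field. Let $F'$ be the algebraic closure of $\mathbb Q$ in $F$. Any finite collection of $F$-groups and morphisms is the fibre at a point $s_0\in V(F)$ of a family over a smooth $F'$-variety $V$. By the implicit function theorem, $V(F')$ is dense in $V(F)$.

Apply this first to $G$. The scheme of isomorphisms between two reductive group schemes is smooth, so the fibres near $s_0$ are isomorphic to $G$. Thus $G$ has a model over $F'$, which we fix.

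Now spread out $H^1\subseteq H\subseteq H'$ to smooth closed subgroup schemes of $G\times V$ with connected fibres, whose successive quotients are constant split tori. For $s\in V(F)$ close to $s_0$, the following hold.

- The fibre $H_s$ is $F$-spherical, since this is an open condition on its Lie algebra.
- The fibre $H^1_s$ has no non-trivial $F$-rational character. Indeed, after shrinking $V$, its maximal torus quotient varies in a family split by a finite étale cover, and the fibres of this cover are locally constant on $V(F)$.
- Condition (6.1) holds for $H^1_s$. Indeed, the integral of a locally constant, compactly supported function along the fibres of a submersion is continuous.

Choosing $s\in V(F')$, we may assume that everything is defined over a number field $k$, that $T$ is $k$-split, and that $k_v=F$ for a place $v$. After a quadratic extension in which $v$ splits, there are two places $v,w$ at which the local field and the groups are the given ones.

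**6.3.** Let $\mathbb A$ be the adele ring of $k$. The quotient $H^1(k)\backslash H^1(\mathbb A)$ has finite volume. Write $\mathrm{Per}(\phi)$ for the integral of $\phi$ over it.

Choose $\Psi=\bigotimes\Psi_u\in C_c^\infty(G(\mathbb A))$ as follows. We take $\Psi_v=f$, and $\Psi_w$ is the characteristic function of an Iwahori subgroup $I$. The other factors are non-negative and non-zero at $1$. The Poincaré series
$$\varphi(g)=\sum_{\gamma\in G(k)}\Psi(\gamma g)$$
is smooth, cuspidal, $I$-invariant and compactly supported modulo $G(k)$.

Since $H^1$ has no rational character, it is the stabilizer of a rational vector $e_0$ in a representation of $G$. The compact set $\mathrm{supp}(\Psi)e_0$ contains finitely many rational vectors. Shrinking the support of $\Psi$ at an Archimedean place, we may assume that $e_0$ is the only one. Unfolding then gives
$$\mathrm{Per}(\varphi)=\int_{H^1(\mathbb A)}\Psi(h)\,dh\ne0.$$

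Let $\|g\|$ be an adelic norm and put $\|g\|_*=\inf_{\gamma\in G(k)}\|\gamma g\|$. Let $\Psi'$ be a test function, acting by right convolution. The standard estimate for cusp forms ([Go]; see also [MW], I.2) gives, for all $b>0$ and all $\phi\in L^2_{\rm cusp}$,
$$|(\Psi'\phi)(g)|\le C_{\Psi',b}\,\|\phi\|_2\,\|g\|_*^{-b}. \tag{6.2}$$
Take $\Psi'$ close to the identity, with $w$-component the idempotent of $I$, so that $\mathrm{Per}(\Psi'\varphi)\ne0$. The linear form $\phi\mapsto\mathrm{Per}(\Psi'\phi)$ is continuous on $L^2_{\rm cusp}$, so it is non-zero on some irreducible summand $\Pi$.

We obtain a rapidly decreasing, $I$-invariant vector $\phi_0\in\Pi$ with $\mathrm{Per}(\phi_0)\neq0$. Let $\mathcal V$ be the span of its translates by $G(k_w)=G(F)$. It is a finite sum of copies of $\Pi_w$, which has Iwahori-fixed vectors. By the theorem of Borel and Casselman [Bo], $\mathcal V$ is a quotient of $\mathrm{Ind}_P^G\tau$ for a finite-dimensional representation $\tau$ of $L_0(F)$.

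**6.4.** Let $\mathcal C$ be the monoid of characters of $T$ by which $H'$ acts on a rational line in some representation of $G$. It generates $X^*(T)$. Indeed, any character of $H'$ is a subquotient $W_2/W_1$ of a representation of $G$, and $\det W_1$ and $\det W_2$ belong to $\mathcal C$.

Let $e$ be a non-zero rational vector with eigencharacter $\omega\in\mathcal C$. For $\gamma\in G(k)$, $h\in H^1(\mathbb A)$ and $t\in H'(k_w)$, we have $\gamma ht\,e=\omega(t)\gamma e$. By the product formula, this vector has height at least $|\omega(t)|$. Its height is also bounded by a constant times a fixed power of $\|\gamma ht\|$. Together with (6.2), this gives
$$|\mathrm{Per}(t\phi)|\le C_{\phi,\omega}\,|\omega(t)|^{-1}\qquad(\phi\in\mathcal V,\ \omega\in\mathcal C). \tag{6.3}$$

The left side is a function on $\mathcal T=H'(F)/H^1(F)$, which is open and of finite index in $T(F)$. Choose a basis $(\eta_i)$ of $X^*(T)$ and a character $\omega_0$ such that $\omega_0\eta_i^{\pm1}\in\mathcal C$ for all $i$. By (6.3), the function $\mathrm{Per}(t\phi)|\omega_0(t)|$ decays exponentially on $\mathcal T$. Hence
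$$Z(\phi,\chi)=\int_{\mathcal T}\mathrm{Per}(t\phi)\,\chi(t)^{-1}dt$$
converges, and is continuous in $\chi$, when $|\chi|$ is close to $|\omega_0|^{-1}$. It defines an element of $\mathrm{Hom}_{H'(F)}(\mathcal V,\chi)$.

By injectivity of the Fourier transform, $Z(\phi_0,\chi_0)\ne0$ for some $\chi_0$ with $|\chi_0|=|\omega_0|^{-1}$. Therefore
$$\mathrm{Hom}_{H'(F)}(\mathrm{Ind}_P^G\tau,\chi)\ne0 \tag{6.4}$$
for all $\chi$ in a non-empty open subset of the complex torus of unramified twists of $\chi_0$.

**6.5.** Let $x$ run over representatives of the finite set $P(F)\backslash G(F)/H'(F)$. Since $H'/H\ne1$, Lemma 3.2(1) gives an element $s_x\in(H'\cap x^{-1}Px)(F)$ whose image in $T(F)$ lies in no compact subgroup.

By Mackey theory, (6.4) implies that for some $x$ the number $\chi(s_x)$ is an eigenvalue of $\tau(xs_xx^{-1})$, up to a modulus factor independent of $\chi$. This confines $\chi$ to finitely many proper closed subvarieties, contradicting 6.4. Proposition 6.1 is proved. ∎

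## 7. Finiteness

In this section, we prove Theorem 1.4.

**7.1.** Let $H$ be connected and $F$-spherical, let $S$ be a split torus normalizing $H$, and let $a\in S(F)$. The element $a$ acts on the $H(F)$-coinvariants of any representation, and commutes there with all $G(F)$-endomorphisms.

**Proposition 7.1.** *For every prime $\ell\neq p$, the operator $a$ on $\mathcal M_{\mathbb Z_\ell}$ satisfies a monic polynomial with coefficients in $\mathfrak Z=\mathfrak Z_{\mathbb Z_\ell}$.*

*Proof.* Fix an embedding $\mathbb Z_\ell\subseteq\mathbb C$, so that $\mathfrak Z$ acts on complex representations. Since $\mathcal M_{\mathbb Z_\ell}$ embeds in $\mathcal M_{\mathbb C}$, it suffices to find a monic polynomial over $\mathfrak Z$ killing $a$ on $\mathcal M_{\mathbb C}$.

By Bernstein's theory ([BD]; see [AAG], 2.1), $\mathcal P_{\mathbb C}$ is a quotient of a finite direct sum of representations
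$$\mathcal I=\mathrm{Ind}_Q^G\Sigma,\qquad \Sigma=\rho\otimes\mathbb C[L(F)/L^0].$$
Here $Q=LU$ is parabolic, $\rho$ is an irreducible cuspidal representation of $L(F)$, and $L^0$ is the subgroup generated by the compact subgroups of $L(F)$. It suffices to treat one space $\mathcal I_H$.

*Step 1.* For $z\in Z_L(F)$, let $u_z$ be the endomorphism of $\mathcal I$ induced by $\Sigma(z)$. We claim that $u_z$ is integral over $\mathfrak Z$.

Choose a finitely generated $\mathbb Z_\ell[L(F)]$-submodule $\Sigma_0$ spanning $\Sigma$ over $\mathbb C$. Then $\mathcal I_0=\mathrm{Ind}_Q^G\Sigma_0$ is $u_z$-stable and spans $\mathcal I$. By Theorem 3.3(3), it is generated by $\mathcal I_0^{K'}$ for some $K'$. By Theorem 3.3(2), this is a finitely generated $\mathfrak Z$-module. The Cayley–Hamilton theorem proves the claim.

*Step 2.* Filter $\mathcal I$ by the finitely many $H(F)$-orbits on $Q(F)\backslash G(F)$. A power of $a$ preserves the filtration, and so does each $u_z$. We claim that, on the coinvariants of each graded piece $\mathcal J$, some power of $a$ acts as $q^iu_z$ with $i\in\mathbb Z$ and $z\in Z_L(F)$.

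After conjugating $H$ and $S$, we may assume that $\mathcal J$ corresponds to the orbit of the identity. Put $H'=HS$. Frobenius reciprocity for compact induction gives a surjection $j:\Sigma\to\mathcal J_H$ with
$$j(\Sigma(b)v)=\delta(b)\,b\cdot j(v),\qquad b\in(H'\cap Q)(F). \tag{7.1}$$
Here $\delta$ is a quotient of modulus characters, so it is the absolute value of a rational character.

Let $H_L$ be as in Lemma 3.2(2). The kernel of $H\cap Q\to L$ is unipotent. Hence the preimage of $H_L^1$ in $H\cap Q$ is connected, has no non-trivial rational character, and maps onto $H^1_L$ on $F$-points. By (7.1), the map $j$ factors through
$$\Sigma_{H^1_L}=\rho_{H_L^1}\otimes\mathbb C[L(F)/L^0].$$
If this space is zero, there is nothing to prove.

Otherwise, let $S'\subseteq H'\cap Q$ be the torus given by Lemma 3.2(1). Its image in $L$ normalizes $H_L$, so it lies in $Z_LH_L$ by Proposition 6.1. By 3.1, some power of $a$ then belongs to $sH(F)$, where $s\in S'(F)$ has the same image in $L$ as $zb$ for some $z\in Z_L(F)$ and $b\in(H\cap Q)(F)$. By (7.1), this power acts on $\mathcal J_H$ as $\delta(b)\delta(s)^{-1}u_z$. This proves the claim.

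*Step 3.* Coinvariants are right exact. So, for some $k\ge1$, a finite product of operators $a^k-q^iu_z$ kills $\mathcal I_H$. These operators commute with each other and with $\mathfrak Z$, and $q$ is a unit in $\mathbb Z_\ell$. By Step 1 and transitivity of integrality, $a$ is integral over $\mathfrak Z$. ∎

**Corollary 7.2.** *For every $\phi\in\mathcal M$, one has $\phi\in\sum_{i\geq1}a^i\phi\,\mathcal H$.*

*Proof.* The ring $\mathfrak Z$ acts on $\mathcal P_{\mathbb Z_\ell}$ through $\mathcal H_{\mathbb Z_\ell}$. Apply Proposition 7.1 to $a^{-1}$ and multiply the relation by a power of $a$. We find that the class of $\phi$ in $\mathcal M/\sum_{i\ge1}a^i\phi\mathcal H$ vanishes after tensoring with $\mathbb Z_\ell$. This holds for every $\ell\neq p$, so the class is zero. ∎

**7.2.** Now let $H$ be any $F$-spherical subgroup and put $X=H\backslash G$. The module $\mathcal M$ is a direct summand of $\mathcal M_X=\mathbb Z[1/p][X(F)/K]$, so it suffices to show that $\mathcal M_X$ is finitely generated.

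Identify $\lambda\in X_*(A)$ with $\lambda(\varpi)$, and fix a Euclidean norm on $X_*(A)\otimes\mathbb R$. By Proposition 5.1, $\mathcal M_X$ is spanned by elements
$$[y,\lambda,c]=y\lambda cK,$$
where $\lambda\in X_*(A)$ and $(y,c)$ runs over a finite subset of $X(F)\times G(F)$.

Call a triple *new* if $[y,\lambda,c]$ does not lie in the $\mathcal H$-module generated by the $[y',\lambda',c']$ with $|\lambda'|<|\lambda|$. By induction on $|\lambda|$, the new triples generate $\mathcal M_X$. We show that there are finitely many.

Suppose not. Then there are new triples $(y,\lambda_n,c)$ with $y,c$ fixed and $|\lambda_n|\to\infty$. Apply Proposition 5.2 to $x_n=y\lambda_n$. All limits below are taken along $\mathcal U$.

**7.3.** Let $\mathfrak h$ be the Lie algebra of the stabilizer of $y$. Write a generator of $\bigwedge^{\dim\mathfrak h}\mathfrak h$ as a sum $\sum e_\omega$ of $A$-weight vectors. The corresponding line for $H_n$ is spanned by
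$$\sum_\omega\varpi^{-\langle\omega,\lambda_n\rangle}e_\omega .$$
The line for $H_\infty$ is therefore spanned by $\sum_{\omega\in\Xi}t_\omega e_\omega$, with $t_\omega\ne0$, for a non-empty set $\Xi$ of weights. For $\omega,\omega'\in\Xi$, the integer $\langle\omega-\omega',\lambda_n\rangle$ is constant for $\mathcal U$-almost all $n$.

Let $S\subseteq A$ be the identity component of the common kernel of these $\omega-\omega'$. It preserves the limit line, so it normalizes $H_\infty$. Moreover, $\lambda_n$ stays at bounded distance from $X_*(S)\otimes\mathbb R$. Since $|\lambda_n|\to\infty$, there is $\alpha\in X_*(S)$ such that the scalar product $(\lambda_n,\alpha)$ tends to $-\infty$.

Apply Corollary 7.2 to $H_\infty$, to $a=\alpha(\varpi)$ and to the class of $cK$. We get an identity in $\mathcal P$ of the form
$$cK-\sum_{i=1}^k (a^icK)\,\theta_i=\sum_j(h_j\phi_j-\phi_j),$$
with $\theta_i\in\mathcal H$, $h_j\in H_\infty(F)$, $\phi_j\in\mathcal P$ and both sums finite.

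Each $\phi_j$ has open stabilizer. By Proposition 5.2, for $\mathcal U$-almost all $n$ we may replace each $h_j$ by an element of $H_n(F)$ without changing $h_j\phi_j$. The $\mathcal H$-linear map $\mathcal P\to\mathcal M_X$ given by $gK\mapsto x_ngK$ then kills the right side. Thus
$$[y,\lambda_n,c]=\sum_{i=1}^k[y,\lambda_n+i\alpha,c]\,\theta_i .$$
For $\mathcal U$-almost all $n$, we have $|\lambda_n+i\alpha|<|\lambda_n|$ for $1\le i\le k$. So $(y,\lambda_n,c)$ is not new. This contradiction proves Theorem 1.4. ∎

## 8. Lifting and reduction

In this section, $H$ is $F$-spherical. We fix a bound $d$ for the depths of the irreducible representations under consideration, and choose $K$ and $\varepsilon$ as in 3.3.

**8.1.** We prove Theorem 1.1(1). By (3.1) and Theorem 1.4, the $\overline{\mathbb Z}_\ell$-module $\mathcal L_H$ is finitely generated. Hence every invariant form is bounded on $\mathcal L$. The rank of $\mathcal L_H$ is $m(\widetilde\pi)$. By Nakayama's lemma, its minimal number of generators is $m(\mathcal L\otimes\overline{\mathbb F}_\ell)$. The inequality follows.

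**8.2.** We prove that (b) implies (a) in Theorem 1.1(2). Let $V$ be a model of a distinguished integral irreducible representation over a finite extension of $\mathbb Q_\ell$, with ring of integers $\mathcal O$ and residue field $\kappa$. Let $\Lambda$ be a non-zero invariant form on $V$, and put
$$\mathcal L'=\{v\in V:\Lambda(gv)\in\mathcal O\text{ for all }g\in G(F)\}.$$
By 8.1, this module spans $V$. By irreducibility, it contains no line. So $\mathcal L'^K$ is finitely generated over $\mathcal O$, and $\mathcal L'$ is an admissible lattice by Lemma 3.4.

By construction, the map $v\mapsto(g\mapsto\Lambda(gv))$ embeds $\mathcal L'\otimes\kappa$ in $C^\infty(H(F)\backslash G(F),\kappa)$. Thus every constituent of the reduction satisfies (a).

**8.3.** Conversely, assume that $H(F)$ is unimodular and that $\pi$ satisfies (a). Choose $\mathcal O$ so that $\pi^K$ has a model $E$ over $\kappa$. Let $\mathcal A$ be the quotient of $\mathcal H_{\mathcal O}$ by the annihilator of $\mathcal M_{\mathcal O}$. The $K$-fixed vectors of $C^\infty(H(F)\backslash G(F),\overline{\mathbb F}_\ell)$ form the dual of $\mathcal M_{\overline{\mathbb F}_\ell}$. Hence $E$ is a simple $\mathcal A$-module.

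**Lemma 8.1.** *The ring $\mathcal A$ has no non-zero nilpotent ideal.*

*Proof.* Embed $\mathcal O$ in $\mathbb C$. The invariant measure on $H(F)\backslash G(F)$ identifies $\mathcal M_{\mathbb C}$ with the space of $K$-fixed compactly supported functions. This is a pre-Hilbert space on which the image of $\mathcal H_{\mathbb C}$ is stable under taking adjoints. A nilpotent ideal of $\mathcal A$ spans a nilpotent ideal of this image. If $\theta$ belongs to it, then $\theta^*\theta$ is nilpotent and self-adjoint, so $\theta=0$. ∎

Choose a minimal prime ideal $\mathfrak P$ of $\mathcal A$ which kills $E$, and put $\mathcal B=\mathcal A/\mathfrak P$. Let $\mathcal Z\subseteq\mathcal B$ be the image of the centre of $\mathcal H_{\mathcal O}$. By Theorem 3.3(1), it is a domain of finite type over $\mathcal O$, and $\mathcal B$ is a finite torsion-free $\mathcal Z$-module.

**Lemma 8.2.** *There is a non-zero $z\in\ell\mathcal Z$ such that $\mathcal M\otimes_{\mathcal H}\widetilde E\ne0$ for every non-zero $\mathcal B$-module $\widetilde E$ on which $z$ is invertible.*

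*Proof.* The noetherian ring $\mathcal A$ has finitely many minimal primes, and their intersection is zero by Lemma 8.1. Let $\mathfrak P'$ be the intersection of those different from $\mathfrak P$. Then $\mathfrak P\mathfrak P'=0$ and $\mathfrak P'\not\subseteq\mathfrak P$. Since $\mathcal A$ has no $\ell$-torsion, it follows that $\ell\notin\mathfrak P$.

Put $\mathcal M'=\mathcal M_{\mathcal O}/\mathcal M_{\mathcal O}\mathfrak P$. If an ideal $\mathfrak I$ of $\mathcal A$ kills $\mathcal M'$, then $\mathfrak I\mathfrak P'$ kills $\mathcal M_{\mathcal O}$. So $\mathfrak I\mathfrak P'=0$ and $\mathfrak I\subseteq\mathfrak P$. Thus $\mathcal M'$ is a faithful $\mathcal B$-module. It is finitely generated by Theorem 1.4, so $\mathcal M'\otimes_{\mathcal Z}\mathrm{Frac}(\mathcal Z)\ne0$.

The algebra $\mathcal B\otimes_{\mathcal Z}\mathrm{Frac}(\mathcal Z)$ is prime and finite-dimensional, hence simple. It is therefore a quotient of a finite sum of copies of that non-zero module. Clearing denominators gives a $\mathcal B$-linear map $\mathcal M'^{\,r}\to\mathcal B$ whose image contains a non-zero $z\in\ell\mathcal Z$. If $z$ is invertible on $\widetilde E$, the induced map $(\mathcal M'\otimes_{\mathcal B}\widetilde E)^r\to\widetilde E$ is onto. ∎

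**8.4.** Let $\widehat{\mathcal Z}$ be the completion of $\mathcal Z$ at the annihilator of $E$, and put $\widehat{\mathcal B}=\mathcal B\otimes_{\mathcal Z}\widehat{\mathcal Z}$. By lifting idempotents, choose an idempotent $e\in\widehat{\mathcal B}$ which acts as the identity on $E$ and kills all other simple modules.

By flatness, $z$ is not a zero divisor in $\widehat{\mathcal B}$. So $\widehat{\mathcal B}e[1/z]\neq0$, and its support contains a maximal ideal $\mathfrak n$ of $\widehat{\mathcal Z}[1/z]$.

The image of $\widehat{\mathcal Z}$ in the residue field of $\mathfrak n$ is a complete local noetherian domain which becomes a field after inverting $z$. It therefore has dimension at most one. Its residue field is finite and $\ell$ is non-zero in it, so it is finite over $\mathcal O$. We thus obtain a local $\mathcal O$-homomorphism $\widehat{\mathcal Z}\to\overline{\mathbb Z}_\ell$ such that $z\neq 0$ in $\overline{\mathbb Z}_\ell$ and $e\ne0$ in $\widehat{\mathcal B}\otimes_{\widehat{\mathcal Z}}\overline{\mathbb Q}_\ell$.

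Let $\widetilde E$ be a simple module of this finite-dimensional algebra with $e\widetilde E\ne0$. It is a simple $\varepsilon\mathcal H_{\overline{\mathbb Q}_\ell}$-module, and it has a stable lattice defined over a finite extension of $\mathcal O$. The idempotent $e$ is non-zero on the reduction of this lattice, so $\pi^K$ occurs in that reduction.

By Lemma 3.4, the irreducible representation $\widetilde\pi=\mathcal P\otimes_{\mathcal H}\widetilde E$ is integral, and its reduction contains $\pi$. It is distinguished by (3.1) and Lemma 8.2. This proves Theorem 1.1(2).

**8.5.** We prove Theorem 1.1(3). For one auxiliary prime $\ell_0\ne p$, Theorem 3.3(1) shows that $\mathcal H_{\mathbb Z_{\ell_0}}$ is generated over its centre by finitely many elements, say $c$. Its subring $\mathcal H$ therefore satisfies the standard polynomial identity of degree $c+1$. It follows that $\dim\pi^K\le c$ for every irreducible $\overline{\mathbb F}_\ell$-representation $\pi$ and every $\ell\neq p$.

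For $r\le c$, consider the $\mathbb Z[1/p]$-scheme of homomorphisms from $\varepsilon\mathcal H$ to the algebra of $r\times r$ matrices whose image spans that algebra. It is of finite type, since $\mathcal H$ is finitely generated. Let $\mathcal E$ be the universal module on it. By Theorem 1.4, the sheaf $\mathcal M\otimes_{\mathcal H}\mathcal E$ is coherent. By (3.1), its fibre dimension at a geometric point is the multiplicity of the corresponding irreducible representation.

By generic smoothness and noetherian induction, there is an integer $D\ge1$ with the following property. Over $\mathbb Z[1/pD]$, each of these finitely many schemes is a finite union of smooth locally closed subschemes on which the fibre dimension is constant.

Let $\ell\nmid pD$. Then $\pi^K$ gives a point of one of these subschemes over a finite field $\kappa$. By Hensel's lemma, it lifts to a point of the same subscheme over the Witt vectors of $\kappa$. By Lemma 3.4, this point defines a lift $\widetilde\pi$ of $\pi$, and $m(\widetilde\pi)=m(\pi)$. The last assertion of (3) follows from this and (1). The proof of Theorem 1.1 is complete. ∎

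**8.6.** Finally, we prove Corollary 1.2. Let $\pi$ be distinguished and supercuspidal, and take $\widetilde\pi$ as in Theorem 1.1(2).

Suppose that $\widetilde\pi$ is not cuspidal. By Theorem 3.3(4), it embeds in a representation induced from an integral cuspidal representation of a proper Levi subgroup. Reducing mod $\ell$, we find that $\pi$ is a subquotient of a properly induced representation, a contradiction.

For a general linear group, integral cuspidal representations have irreducible reduction ([V1], III.1.1). So $\widetilde\pi$ is then a lift of $\pi$. ∎
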